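# Density of stable ergodicity among partially hyperbolic diffeomorphisms of class $C^r$, $r\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $r\in\{3,4,\dots,\infty\}$, ergodicity holds on an open and dense set of $C^r$ volume preserving partially hyperbolic diffeomorphisms of a closed manifold. This confirms the Stable Ergodicity Conjecture of Pugh and Shub in these regularities. We assume no center bunching, dynamical coherence or pinching, and the center may have any dimension. More precisely, for each $\alpha>0$, the smooth maps that are stably Kolmogorov in the $C^{2+\alpha}$ topology are $C^r$-dense for all $r\ge2$. Stability in the $C^2$ topology itself is not obtained.

## 1. Introduction

A basic problem of smooth ergodic theory is to decide how often a conservative system is ergodic. KAM theory produces open sets of non-ergodic systems. The work of Hopf, Anosov and Sinai produces open sets of ergodic ones, the uniformly hyperbolic systems. After Grayson, Pugh and Shub [GPS] found a stably ergodic map that is not uniformly hyperbolic, attention turned to a larger class.

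Throughout, $M$ is a closed connected manifold of dimension $d$ with a smooth probability volume $m$.

**Definition 1.1.** A diffeomorphism $f$ is *partially hyperbolic* if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, and a metric such that unit vectors $v^*\in E^*(x)$ satisfy
$$|Dfv^s|<|Dfv^c|<|Dfv^u|,\qquad |Dfv^s|<1<|Dfv^u|.$$
We write $\mathcal{PH}^r$ for the space of such $C^r$ diffeomorphisms that preserve $m$.

**Conjecture 1.2** (Pugh–Shub [PS1, PS2]). *For every $r\ge2$, the ergodic diffeomorphisms contain an open and dense subset of $\mathcal{PH}^r$.*

**Theorem A.** *Conjecture 1.2 holds for every $r\in\{3,4,\dots,\infty\}$.*

This is a corollary of Theorem B, stated in Section 2. For $r=2$ we fall short: we get a $C^2$-dense set of maps whose ergodicity is stable in the $C^{2+\alpha}$ topology.

### 1.1. Stable ergodicity and accessibility

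Pugh and Shub proposed to show that accessibility is dense and that it implies ergodicity. Burns and Wilkinson [BW2] proved the second statement under *center bunching*, which bounds the nonconformality of $Df|E^c$ in terms of the hyperbolic rates. Conjecture 1.2 is known when $\dim E^c=1$ [RRU]. In the $C^1$ topology, stable accessibility [DW] and stable ergodicity [ACW] are dense.

For larger centers and $r\geq2$, there are density results:

- for compact group extensions [BW1];
- for classes of maps with two-dimensional center [HS, AV, LP];
- in any center dimension, by Leguil and Zhang [LZ], under dynamical coherence, center bunching, strong pinching and a hypothesis on the center foliation.

These results obtain ergodicity from accessibility, and so they concern center bunched maps. Other mechanisms for stable ergodicity with two-dimensional center appear in [Ob, Co].

Theorem A applies, for instance, near the product of a conservative Anosov map with any conservative diffeomorphism that it dominates. Its proof uses neither accessibility nor the theorem of [BW2].

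### 1.2. Idea of the proof

Without bunching, holonomies distort small balls badly. Moreover, a $C^{2+\alpha}$-small perturbation gives us little control of the Lyapunov exponents of volume. We therefore work along selected orbits, which may form a null set. There are three steps.

1. We call a smooth map *rough* if $E^u$ satisfies no smooth linear relation along stable leaves, and vice versa. Rough maps are open and dense (Sections 4 and 5). A rough map with tiny random noise mixes much faster than the noise alone could explain (Section 6). This step uses many derivatives.
2. We freeze the noise. For the resulting map, *every* unstable leaf contains orbits whose derivative has a prescribed spectrum at all times (Section 7). This property is $C^1$-open.
3. Near such an orbit, the holonomies around thin $su$-loops are nearly translations in suitable coordinates, and these translations span the center. This needs only $C^{2+\alpha}$ regularity (Section 8). It forces bisaturated sets to be locally trivial (Section 9).

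Several ideas come from earlier work. Non-smoothness of invariant bundles as a source of non-integrability is the idea behind the templates of [Ts, TZ, EPZ]. Our adapted balls play the role of the juliennes of [PS2, BW2], and the charts of Section 6 follow [NSW, St]. Random perturbations with many independent parameters are used in [LZ]. Gluing matrix products by noise appears in [FGQ]. The selected orbits behave like a blender [BD, ACW].

**Convention.** $A\lesssim B$ means $A\le CB$, where $C$ is independent of the points and of the parameters $n,\delta$ below. The letter $c$ denotes small positive constants. We put $d_*=\dim E^*$ and assume $d_c\geq 1$, since the Anosov case is classical.

## 2. Main result

A function is *essentially bisaturated* if, in every foliation box of $\mathcal W^s$ or of $\mathcal W^u$, it agrees almost everywhere with a function constant on plaques. We use the same term for a set whose indicator has this property. For $f\in\mathcal{PH}^2$, invariant sets are essentially bisaturated by Hopf's argument. So are the sets in the Pinsker algebra ([BP]; see [BW2]).

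**Theorem B.** *Fix $\alpha\in(0,1)$. Consider the maps $f\in\mathcal{PH}^\infty$ such that, for every volume preserving $g$ that is $C^{2+\alpha}$-close to $f$, each essentially bisaturated set of $g$ has measure $0$ or $1$. These maps are $C^r$-dense in $\mathcal{PH}^r$ for every $r\in\{2,3,\dots,\infty\}$.*

Such $g$ are ergodic and have the Kolmogorov property. For $r\ge3$, a $C^{2+\alpha}$-open set is $C^r$-open, so Theorem A follows.

## 3. Preliminaries

### 3.1. Invariant foliations

All maps below lie in a small $C^1$-neighbourhood of one partially hyperbolic map. We fix $\lambda,\Lambda>0$ and a continuous function $\mu>1$ such that each of them satisfies $\|Df^{\pm1}\|\le e^\Lambda$, $\|Df^{-1}|E^u\|\le e^{-2\lambda}$ and
$$\|Df^k|E^{cs}\|\lesssim e^{-2\lambda k}\mu_k,\qquad \|(Df^k|E^u)^{-1}\|\lesssim e^{-2\lambda k}\mu_k^{-1}.\tag{3.1}$$
Here $\mu_k$ is the product of $\mu$ along $k$ steps of the orbit. We require the same of $f^{-1}$, with another function $\mu$.

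We use the following standard facts for $C^2$ maps [HPS, BP, PSW]. The exponent $\theta>0$ depends only on the neighbourhood.

- The invariant bundles are $\theta$-Hölder. The plaques of $\mathcal W^s$ are uniformly as smooth as $f$ and vary continuously with $f$. Forward iterates have bounded distortion on them.
- $M$ is covered by finitely many stable foliation boxes with bi-$\theta$-Hölder coordinates $(\sigma,q)$, in which the plaques are $\{q=\text{const}\}$. There $m$ has the form $\varrho(\sigma,q)\,d\sigma\,d\nu(q)$, with $\varrho$ positive and $\theta$-Hölder.
- If $f$ is smooth, $\varrho$ is uniformly smooth in $\sigma$. By interpolation, the first leafwise derivatives of $\varrho$ and of $E^s$ are $\theta$-Hölder.

The same holds for $\mathcal W^u$.

Finally, there is $C_1=C_1(\Lambda,d)$ with the following property for large $j$:

(3.2) Moving an orbit segment of length at most $2j$ by at most $e^{-C_1j}$ multiplies the exterior powers of its derivative by $I+O(e^{-\Lambda j})$.

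### 3.2. Products of matrices

**Lemma 3.1.** *Let $A_k$, $a\le k<b$, be uniformly bounded linear maps. Suppose they respect splittings $E_k\oplus F_k$ with angles bounded below and are invertible on $F_k$. Let $\beta_k>0$ be weights with bounded consecutive ratios such that, for some $\kappa>0$,*
$$\|A_{l-1}\cdots A_k|E_k\|\lesssim e^{-\kappa(l-k)}\frac{\beta_l}{\beta_k},\qquad \|(A_{l-1}\cdots A_k|F_k)^{-1}\|\lesssim e^{-\kappa(l-k)}\frac{\beta_k}{\beta_l}.$$
*Then $W_{k+1}=A_kW_k+G_k$ has a unique solution with prescribed components $W_a^E$ and $W^F_b$, and*
$$\max_k\frac{|W_k|}{\beta_k}\lesssim\frac{|W^E_a|}{\beta_a}+\frac{|W^F_b|}{\beta_b}+\max_k\frac{|G_k|}{\beta_k}.$$
*This remains true for a sum of two such weights, and after small perturbations of the $A_k$ and of the two boundary projections.*

*Proof.* Solve the $E$-part forwards and the $F$-part backwards, and sum the geometric series. A small perturbation is absorbed into the left side. ∎

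Fix $\chi_1\ge\dots\ge\chi_d$. For a sequence of matrices with $\|A_k^{\pm1}\|\le e^\Lambda$, let $A_I$ be the product over an interval $I$, and put
$$\operatorname{dev}(I)=\max_k\big|\log\|{\wedge^k}A_I\|-|I|(\chi_1+\dots+\chi_k)\big|.$$

**Lemma 3.2.** *Let $\varepsilon$ be small compared with the nonzero differences $\chi_i-\chi_j$, and let $p$ be large. Cut time into blocks of length $p$. If $\operatorname{dev}\le\varepsilon p$ on each block and on each pair of consecutive blocks, then $\operatorname{dev}(I)\le C(d)\,\varepsilon|I|$ for every interval $I$ that is a union of blocks.*

*Proof.* We use the avalanche principle [DK]. Suppose matrices $B_j$ satisfy $\|B_jB_{j-1}\|\ge\beta\|B_j\|\|B_{j-1}\|$, and the ratio of their second to their first singular value is at most $c\beta^2$. Then $\log\|B_{l-1}\cdots B_0\|$ equals
$$\sum_{j=1}^{l-1}\log\|B_jB_{j-1}\|-\sum_{j=1}^{l-2}\log\|B_j\|+O(l).$$
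Apply this to the $k$-th exterior powers of the blocks, with $\beta=e^{-3\varepsilon p}$, whenever $\chi_k>\chi_{k+1}$. The cases $k=0,d$ are trivial. For the other $k$, the upper bound follows from submultiplicativity. The lower bound follows from concavity of $k\mapsto\log\|\wedge^kA_I\|$. ∎

## 4. Rough diffeomorphisms

Fix an integer $K$, large in terms of $\lambda,\Lambda,d$. Let $\|\cdot\|_K$ be the leafwise $W^{K,\infty}$ norm, and let $\mathbf e$ be a unit $d_u$-vector spanning $E^u$.

**Definition 4.1.** A *relation* for $f\in\mathcal{PH}^\infty$ is a nonzero $W^{K,\infty}$ section $\omega$ of $\wedge^{d_u}T^*M$, over an open subset of a stable leaf, such that $\omega(\mathbf e)\equiv0$. We call $f$ *rough* if neither $f$ nor $f^{-1}$ has a relation.

**Lemma 4.2.** *There is $L$, locally uniform in the $C^{K+2}$ topology, such that the following hold.*

1. *If $f$ has a relation, it has a normalized one: it is defined on the unit plaque about some point $x$, with $|\omega(x)|\ge\frac12$ and $\|\omega\|_K\le L$.*
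2. *Roughness is open in $\mathcal{PH}^\infty$.*
3. *If $f$ is rough, there is $\vartheta>0$ such that every compactly supported section over a stable leaf satisfies*
$$\sup|\omega|\lesssim(\sup|\omega(\mathbf e)|)^{\vartheta}\,\|\omega\|_K^{1-\vartheta}.\tag{4.1}$$

*Proof.* For a section over a whole stable leaf we have $\|f^*\omega\|_0\ge e^{-\Lambda d}\|\omega\|_0$ and
$$\|\nabla^Kf^*\omega\|_0\le e^{\Lambda d-2\lambda K}\|\nabla^K\omega\|_0+C\|\omega\|_{K-1}.$$
By interpolation, $Q(\omega)=\|\omega\|_K/\|\omega\|_0$ satisfies $Q(f^*\omega)\le\frac12Q(\omega)+C$. So after $k\le1+\log_2Q(\omega)$ pullbacks, $Q$ is at most a constant $L$. Dividing by the supremum and restricting to a suitable plaque gives a normalized section. Applied to a cut-off relation, this proves (1).

Normalized sections form a $C^0$-precompact family whose limits are nonzero and of class $W^{K,\infty}$. This is also true when $f$ varies, which proves (2).

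If $f$ is rough, the same compactness gives $\sup|\omega(\mathbf e)|\ge c$ for normalized sections. Undoing the $k$ pullbacks costs a factor $e^{2\Lambda dk}$, which is bounded by a power of $Q(\omega)$. This gives (3). ∎

## 5. Random perturbations

### 5.1. Basic constructions

**Construction 5.1.** Fix $f\in\mathcal{PH}^\infty$ and an integer $r\geq K+2$. Let $\delta$ be small and put $\eta=\delta^{r+d+3}$. Take a maximal $\delta$-separated set in $M$, and call its points *cells*. About each cell use a volume preserving chart from a fixed finite atlas, translated so that the cell is the origin.

For each cell independently, choose a matrix $A$ and a vector $b$ uniformly in the balls of radius $\eta$. Put $G(A)=(I+A)/\det(I+A)^{1/d}$. The map $y\mapsto G(A)y+b$ is generated by a divergence-free affine field. Cutting off a primitive of this field gives a volume preserving diffeomorphism that equals the affine map within $2\delta$ of the cell and is supported within $C\delta$ of it.

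Let $h$ be the composition of these diffeomorphisms in a fixed order. Then $h\to\mathrm{Id}$ in $C^r$ as $\delta\to0$.

We compare the random map $g=h\circ f$ with *noisy orbits* $x_{k+1}=h_k(f(x_k))$, where the $h_k$ are independent copies of $h$. We write $D_j$ for the derivative along $j$ noisy steps.

The law $\mathcal K(x,\cdot)$ of $h(x)$ defines a Markov kernel preserving $m$. Its density is $\lesssim\eta^{-d}$ everywhere and $\gtrsim\eta^{-d}$ within $c\eta$ of $x$. To see this, condition on all cells but the nearest. For the lower bound, require the boundedly many neighbouring cells to have small parameters.

**Lemma 5.2.** *For every starting point, every $j\ge1$ and every unit $\mathbf w\in\wedge^kTM$ at that point,*
$$\mathbb E\log\big(\|{\wedge^k}D_j\|/|{\wedge^k}D_j\mathbf w|\big)\lesssim\log(1/\eta).$$

*Proof.* Condition on everything except the parameters $(A,b)$ of the cell nearest to $f(x_0)$ in the first step. Let $z$ be the position just after that cell acts. Then $D_j=B(z)G(A)R$, where $R^{\pm1}$ are fixed and bounded.

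The law of $(A,z)$ is at most a constant times a product of uniform laws on balls of radius comparable to $\eta$. So we may fix $z$ and integrate in $A$. It suffices to bound the mean of $-\log|P(A)|$, where $P(A)=\omega(\wedge^k(I+A)\mathbf w')$ for unit $\omega$ and $\mathbf w'$.

The polynomial $P$ is nonzero because $\wedge^k$ is irreducible. By compactness, its supremum on the $\eta$-ball is $\gtrsim\eta^d$. The Remez inequality finishes the proof. ∎

### 5.2. Sampling an unstable leaf

Let $n$ be comparable to $\delta^{-1/8}$. Fix $\kappa\in(0,\lambda/2)$, and put $t=e^{-\kappa n}$ and $n'=\lceil\kappa n/\lambda\rceil$.

A *model* consists of a map $\gamma$ from the $t$-ball of $\mathbb R^{d_u}$ to $M$ and, for each $u$ in that ball, a property $\mathcal P_u$ of orbit segments on $[-n,n]$ and their derivatives. We require that, given any segment up to time $n'$, its noisy continuation has $\mathcal P_u$ with probability at least $\frac12$.

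**Lemma 5.3.** *Fix at most $e^{Cn}$ models. With probability tending to one as $\delta\to0$, the following holds for each of them. If $\gamma$ is $e^{-3\Lambda n}$-close to the coordinate parametrization of a ball in an unstable plaque of $g$, then the $g$-orbit of some $\gamma(u)$ has $\mathcal P_u$.*

*Proof.* Choose $Q=n^2$ independent uniform points $u_i$. Call the tuple *free* if each point $g^k\gamma(u_i)$ with $n'\le k\le n$ is farther than $C'\delta$ from all the other points $g^l\gamma(u_j)$ with $|l|\le n$. Here $C'$ is large enough that such points use different cells.

First fix $h$, and suppose $\gamma$ is close to an unstable ball. We may estimate freeness on the ball itself, since the orbits stay $e^{-2\Lambda n}$-close. For $k\ge n'$, bounded distortion shows that the law of the $k$-th iterate of a uniform point is at most a constant times a mixture of normalized volumes on small unstable plaques.

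Such a plaque gives mass $O(\delta)$ to any ball of radius $2C'\delta$. For $l<k$ it also gives mass $O(\delta)$ to $\{y:d(g^{l-k}y,y)\le2C'\delta\}$, because $g^{l-k}$ contracts the plaque. So the tuple is free with probability $1-O(n^6\delta)\geq\frac12$.

Now fix the tuple and let $h$ be random. Reveal the cells used by all $Q$ orbits during $[-n,n']$, and then follow the orbits one after another. While freeness holds, each step uses unrevealed cells and so is a noisy step. Hence the probability that the tuple is free and no orbit has its property is at most $2^{-Q}$.

By Fubini's theorem, a given model fails with probability at most $2\cdot2^{-Q}$. Sum over the models. ∎

If $r\ge K'+2$, rounded Taylor polynomials of degree less than $K'$ give $e^{Cn}$ maps that approximate all unstable $t$-balls of all the maps $g$ within $O(t^{K'})$. The same holds for sections bounded in $W^{K',\infty}$. When $\kappa K'$ is large, (3.2) makes this error negligible.

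**Proposition 5.4.** *Rough maps are open and dense in $\mathcal{PH}^\infty$.*

*Proof.* By openness and symmetry it suffices to remove the relations of $f^{-1}$. Put $k=d-d_s$. Through the volume form, a relation of $g^{-1}$ is a field $\mathbf w$ of $k$-vectors along an unstable plaque whose exterior product with $\wedge^{d_s}E^s$ vanishes. By (3.1),
$$|{\wedge^k}Dg^n\mathbf w|\lesssim e^{-\lambda n}\|{\wedge^k}Dg^n\|\,|\mathbf w|.$$

Take $\kappa$ so small that $2\Lambda dn'<\lambda n/4$. As models, take the polynomial approximations $(\gamma,\bar{\mathbf w})$ of normalized relations on $t$-balls. Let $\mathcal P_u$ be the property
$$|{\wedge^k}Dg^n\bar{\mathbf w}(u)|\ge e^{-\lambda n/2}\|{\wedge^k}Dg^n\|.$$
These are models by Lemma 5.2 and Markov's inequality. Since $K$ is large, Lemma 5.3 shows that with high probability $g^{-1}$ has no normalized relation. Finally, $r$ is arbitrarily large. ∎

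## 6. Fast mixing of noisy orbits

**Proposition 6.1.** *Let $f$ be rough, and fix $r$ and $c_0>0$. For small $\delta$ and every starting point, the law of the noisy orbit at any time $\geq\delta^{-c_0}$ is within $\delta$ of $m$ in total variation.*

In this section $f$ is fixed, smooth and rough.

### 6.1. Vector fields adapted to an orbit segment

Embed $M$ isometrically in a Euclidean space. Let $V_j$ be the tangential parts of the basis vectors, so that $v=\sum v_jV_j$ for every tangent vector $v$. Choose smooth complementary bundles $F^u,F^{cs}$ close to $E^u,E^{cs}$. For a vector field $W$, regard $W^k=Df^kW$ as a vector-valued function on $M$.

Consider a *window* $[a,b]\ni0$ of length $n$. By Lemma 3.1 there are unique vector fields $Z_i,Y_j$ with
$$Z_i^a\in F^u,\quad Z_i^b-V_i\in F^{cs},\qquad Y_j^a-V_j\in F^u,\quad Y_j^b\in F^{cs}.$$
By uniqueness, every vector field satisfies
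$$W=\sum_jW^a_jY_j+\sum_iW^b_iZ_i.\tag{6.1}$$

The *unstable generators* are the $Z_i$ and the $D_{ilj}=Z^a_{il}Y_j$, where $Z^a_{il}$ is the $l$-th coordinate of $Z_i^a$. The *stable generators* are the unstable generators of $f^{-1}$ for $[-b,-a]$. Let $\mathcal X$ be the set of all generators. Let $\mathcal X'$ be the same set for a window with one more time at one end.

A function is *tame* if it and each of its iterated derivatives $\mathbf X$ along $\mathcal X\cup\mathcal X'$ are bounded independently of $n$.

**Lemma 6.2.**

1. *For $k\in[a,b]$, the map $f^k$ is tame, and so is $Y_j^a$. For $X\in\mathcal X$, the function $X^k$ and its iterated derivatives are $O(e^{-\lambda\min(k-a,\,b-k)})$.*
2. *The fields $e^{-(2\Lambda+2)n}V_j$ are tame combinations of generators.*
3. *$\mathcal X$ and $\mathcal X'$ are tame combinations of each other.*

*Proof.* Extend $Df$ by zero on the normal bundle to a smooth matrix function $A$, so that $W^{k+1}=A(f^k)W^k$. We prove by induction on the length of $\mathbf X$ that
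$$|\mathbf Xf^k|\lesssim1,\qquad|\mathbf XZ_i^k|\lesssim e^{-\lambda(b-k)}\frac{\mu_k}{\mu_b},\qquad|\mathbf XY_j^k|\lesssim e^{-\lambda(k-a)}\frac{\mu_k}{\mu_a}.$$

Assume the first bound up to length $p$. Apply $\mathbf X$ to the recursion and to the boundary conditions for $Z_i$. This gives the same problem for $\mathbf XZ_i^k$, with error terms that are bounded multiples of shorter derivatives of $Z_i^k$. Lemma 3.1 gives the second bound up to length $p$, and likewise the third. Multiplying them gives $|\mathbf XD^k_{ilj}|\lesssim e^{-\lambda n}$.

The same holds for $f^{-1}$ and for the other window. Since $Xf^k=X^k$, the first bound holds up to length $p+1$. This proves (1). The same induction with only an initial condition shows that $e^{-(\Lambda+1)n}Df^{l-k}(f^k)$ is tame for $k,l\in[a,b]$.

Let $\mathcal J$ be the ideal of tame functions generated by the $Z^a_{il}$. By (6.1), a field $W$ is a tame combination of unstable generators if and only if $W^b$ is tame and the coordinates of $W^a$ lie in $\mathcal J$.

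If $W^a\in F^u$, then $W^a=\sum W^b_iZ^a_i$. Taking the trace of this identity on $F^u$ gives $e^{-(\Lambda+1)n}\in\mathcal J$. Statement (2) follows.

For (3), it suffices by symmetry to show that $\mathcal J$ is the same for both windows. If $b$ changes, (6.1) expresses each family $Z_i$ tamely in terms of the other. If $a$ changes, it gives
$$Z_i=Z_i'-\sum_jZ'^{a}_{ij}Y_j,$$
and a symmetric formula. The coordinates of a field at two consecutive times generate the same ideal, so the two ideals agree. ∎

### 6.2. Weak derivatives of almost saturated functions

Fix $\kappa>0$. Call $\Omega\ge|V|$ a *majorant* of $V$ for $[a,b]$ if the following hold:

- on each stable box, $V\circ f^{-a}$ is within $e^{-\kappa n}\Omega\circ f^{-a}$ of a function constant on plaques;
- on each unstable box, $V\circ f^{-b}$ is within $e^{-\kappa n}\Omega\circ f^{-b}$ of a function constant on plaques.

**Lemma 6.3.** *There are $K'$ and $c>0$ such that, for $X\in\mathcal X$ and smooth $h$,*
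$$\Big|\int V\,Xh\,dm\Big|\lesssim\int\Omega|h|\,dm+e^{-cn}\mathcal N,\qquad\mathcal N=\int\Omega\sum_{|\mathbf X|\le K'}|\mathbf Xh|\,dm.$$

*Proof.* We may assume that the window is $[0,n]$, that $X$ is unstable, and that $h$ is supported inside a stable box. At a cost $O(e^{-\kappa n}\mathcal N)$, we may also assume that $V$ is constant on the plaques of this box.

*Step 1: true unstable fields.* Let $\tilde V_i$ be the projection of $V_i$ to $E^u$ along $F^{cs}$. Its divergence $J_i$ is $\theta$-Hölder. Put $\tilde Z_i=(f^n)^*\tilde V_i$. By (6.1),
$$\tilde Z_i=Z_i+\sum_{j,l}(\Pi_n)_{jl}D_{ilj},\tag{6.2}$$
where $\Pi_n$ is the projection to $E^u$ along $Df^{-n}F^{cs}$. It is a smooth function of $E^u$ and of the tame functions $Y_j^0$. It differs by $O(e^{-\lambda n})$ from the projection $\Pi$ along $E^{cs}$.

*Step 2: derivatives along stable leaves.* Apply (6.2) to $f^{-1}$. It writes a fixed family of fields spanning $E^s$ as combinations of generators. The coefficients are smooth functions of tame functions and of $E^s\circ f^n$, and the latter has bounded derivatives along stable leaves.

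By induction on $j$, tame functions have bounded $C^j$ norms along stable leaves. Also, the $j$-th leafwise derivatives of any function $H$ are $\lesssim\sum_{|\mathbf X|\le j}|\mathbf XH|$. Applying this to $Y^0_j$ and letting $n\to\infty$ shows that $E^{cs}$ is smooth along stable leaves.

*Step 3: an approximate relation.* Integrate by parts along unstable leaves, using a partition of unity at time $n$. Since $|\tilde Z_i|\lesssim e^{-\lambda n}$,
$$\Big|\int\psi V(\tilde Z_ih+hJ_i\circ f^n)\,dm\Big|\lesssim\big(e^{-\kappa n}\|\psi\|_{C^0}+e^{-\lambda n}\|\psi\|_{C^1}\big)\mathcal N.$$
By mollifying $\psi$, we may replace the right side by $e^{-cn}\|\psi\|_{C^\theta}\mathcal N$.

The function $J_i\circ f^n$ is within $O(e^{-cn})$ of a function $\bar J$ constant on stable plaques. Put
$$S=V(Z_ih+h\bar J),\qquad T_{lj}=V\,D_{ilj}h.$$
The endomorphism $T$ vanishes on $F^u$ and takes values in $F^u$.

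Let $\alpha_0$ be a $d_u$-form with kernel $E^{cs}$, normalized on $F^u$. Put $\omega=S\alpha_0+T\cdot\alpha_0$, where $T$ acts as a derivation. Then
$$\omega(\mathbf e)=(S+\operatorname{tr}T\Pi)\,\alpha_0(\mathbf e).$$
The map $(S,T)\mapsto\omega$ has a Hölder left inverse. By (6.2),
$$\Big|\int\psi\,\omega(\mathbf e)\,dm\Big|\lesssim e^{-cn}\|\psi\|_{C^\theta}\mathcal N.\tag{6.3}$$
By Step 2 and Sobolev embedding on plaques, $\int\|\omega(\cdot,q)\|_K\,d\nu(q)\lesssim\mathcal N$ if $K'=K+d+1$.

*Step 4: use of roughness.* Take a partition of unity $\psi_p(q)$ of the transversal at scale $t$, with $O(t^{-d})$ elements. In local coordinates put
$$\omega_p(\sigma)=\int\varrho\,\omega(\sigma,q)\psi_p(q)\,d\nu(q).$$
Regard $\omega_p$ as a section over one plaque that meets the support of $\psi_p$. Put $\mathcal N_p=\int\|\omega(\cdot,q)\|_K\,\psi_p\,d\nu$. Then $\|\omega_p\|_K\lesssim\mathcal N_p$ and $\sum\mathcal N_p\lesssim\mathcal N$.

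Test (6.3) with $\psi_p(q)$ times a mollifier of scale $t$ in $\sigma$. This gives
$$\sup|\omega_p(\mathbf e)|\lesssim t^{\theta^2}\mathcal N_p+t^{-d-1}e^{-cn}\mathcal N.$$
Choose $t$ to be a small power of $e^{-cn}$. Then (4.1) and Hölder's inequality give $\sum_p\sup|\omega_p|\lesssim e^{-c'n}\mathcal N$.

Hence $\omega$ has an exponentially small integral, relative to $\mathcal N$, against any fixed Hölder field. In particular this holds for $\int S\,dm$ and $\int T_{lj}\,dm$, which proves the lemma. ∎

### 6.3. Charts

Put $\ell=e^{-\varepsilon'n}$ with $\varepsilon'K'\le c$, where $K'$ and $c$ come from Lemma 6.3. Choose $J$ with $\ell^J\le e^{-(2\Lambda+2)n}$. Let $\mathcal Z$ consist of the iterated brackets of length at most $J$ of the fields $\ell X$, $X\in\mathcal X$.

A $q$-fold derivative of a tame function along $\mathcal Z$ is $O(\ell^q)$. By Lemma 6.2(2), the fields $\ell^{J+1}V_j$ are tame combinations of $\mathcal Z$, and hence so are all longer brackets. Thus $\mathcal Z$ is closed under brackets, up to tame coefficients.

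Let $\mathfrak B(x,\rho)$ be the ball for the metric in which $\sum c_ZZ$ has length at most $\sum|c_Z|$.

**Lemma 6.4.** *There is $\rho>0$ such that, for large $n$, every $x$ has a chart $\Phi\colon B(\rho)\to M$ with $\Phi(0)=x$ and the following properties. In the chart, the fields of $\mathcal Z$ are bounded in every $C^p$, and $d$ of them form the standard basis at $0$. Moreover $m(\Phi B(\rho'))\gtrsim m(\Phi B(\rho))$ for each fixed $\rho'<\rho$.*

*Proof.* Among the determinants of $d$-tuples from $\mathcal Z$, let $\Delta=\det(Z_1,\dots,Z_d)$ be largest at $x$. At every point the largest determinant is $\gtrsim\ell^{q-1}$, where $q=d(J+1)+1$.

The derivative of a determinant along $Z\in\mathcal Z$ is $\operatorname{div}Z$ times itself, plus a tame combination of determinants. In ratios of determinants the divergence cancels. So the ratios to $\Delta$ satisfy a Riccati system with tame coefficients. They are therefore bounded, with all their $\mathcal Z$-derivatives, on a ball $\mathfrak B(x,c)$. By Cramer's rule, the same is true of the coefficients of all fields of $\mathcal Z$ in the frame $Z_i$, and of the structure functions $c^k_{li}$ of this frame.

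Put $\Phi(t)=\exp(\sum t_iZ_i)x$, and write $\partial_{t_j}[\Phi(st)]=\sum_k a^k_j(s,t)Z_k$. Then
$$\partial_sa^k_j=\delta^k_j+\sum_{i,l}t_i\,a^l_j\,c^k_{li}(\Phi(st)),\qquad a(0,t)=0.$$
So $a(1,t)=I+O(|t|)$. A $C^p$ bound on $a$ gives a $C^{p+1}$ bound on $c^k_{li}\circ\Phi$, and hence on $a$. This proves the derivative bounds.

Suppose $\Phi$ is not injective on a small ball. Then some unit combination $Z$ of the $Z_i$ has a closed orbit of period at most $1$ in its image. Every derivative of a periodic function vanishes somewhere, so Rolle's theorem bounds the speed of this orbit by its $q$-th derivative, which is $O(\ell^q)$. This contradicts $|Z|\gtrsim|\Delta|\gtrsim\ell^{q-1}$.

Finally, the density of $\Phi^*m$ is comparable to $|\Delta\circ\Phi|$. By Taylor's formula along rays, $\Delta\circ\Phi$ is within $O(\ell^q)$ of a polynomial of degree less than $q$. This polynomial has size $\gtrsim\ell^{q-1}$ at $0$. Equivalence of norms on polynomials gives the volume estimate. ∎

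### 6.4. Averaging operators

Use the windows $[-\lfloor n/2\rfloor,\lceil n/2\rceil]$. Fix $\rho_1$ such that $\mathfrak B(x,2\rho_1)\subset\Phi B(\rho)$, and put
$$\mathcal A_n\Omega(x)=\frac1{m(\Phi B(\rho))}\int_{\mathfrak B(x,\rho_1)}\Omega\,dm.$$
The row and column integrals of this kernel are at most $1$, so $\|\mathcal A_n\|_{L^2}\le1$.

For $h$ supported in $\mathfrak B(x,\rho_1)$, put $\mathcal L_V(h)=\int Vh\,dm/m(\Phi B(\rho))$. Let $p=K'+J$. Expanding brackets and applying Lemma 6.3 gives, with norms taken in the chart,
$$|\mathcal L_V(Zh)|\lesssim\ell\,\|h\|_{C^p}\,\mathcal A_n\Omega(x),\qquad Z\in\mathcal Z.$$

So $\mathcal L_V(h)$ changes by at most this amount when $h$ is composed with $\exp(\sum s_iZ_i)$ for small $s$. Average over $s$ with a fixed small bump function. This replaces $h$ by $\int k(\cdot,t)h(t)\,dt$, where $k\ge0$ is bounded in $C^1$ and $k_0=k(\cdot,0)\gtrsim1$ near $0$. Define
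$$M_nV(x)=\mathcal L_V(k_0)/\mathcal L_1(k_0).$$
The denominator is $\gtrsim1$ by Lemma 6.4.

Put $\varsigma=1/(p+d+1)$. Call $h\ge0$ *admissible* if it is supported in $B(C\ell^\varsigma)$, its $j$-th derivatives are $O(\ell^{-\varsigma j})$, and $h(0)\gtrsim1$. For such $h$,
$$\mathcal L_V(h)=\Big(\int h\,dt\Big)\big(\mathcal L_V(k_0)+O(\ell^\varsigma\mathcal A_n\Omega(x))\big).$$
Dividing by the same formula for $V=1$ gives
$$\frac{\int Vh\,dm}{\int h\,dm}=M_nV(x)+O(\ell^\varsigma\mathcal A_n\Omega(x)).$$

Let $d(x,y)\le\ell^{J+3}$. By Lemma 6.2(2) and (3), the standard bump of radius $\ell^\varsigma$ in the chart for $(n+1,y)$ is admissible for $(n,x)$. If $\Omega_n,\Omega_{n+1}$ are majorants for the two windows, we conclude that
$$|M_nV(x)-M_{n+1}V(y)|\lesssim e^{-cn}\big(\mathcal A_n\Omega_n(x)+\mathcal A_{n+1}\Omega_{n+1}(y)\big).\tag{6.4}$$

The operators $M_n$ are uniformly bounded on $L^2$, and each has a bounded kernel. By Lemma 6.2(1), they average over sets of diameter $O(e^{-\lambda n/2})$. So $M_nV\to V$ in $L^2$.

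If $V$ is the indicator of an essentially bisaturated set, take $\Omega=1$. Then (6.4) shows that $M_nV$ converges uniformly to a continuous function. Since $M$ is connected, the set is trivial. Hence *every essentially bisaturated function of $f$ is constant.*

### 6.5. Proof of Proposition 6.1

Let $PV=(\mathcal KV)\circ f$. After one step the law has density $\lesssim\eta^{-d}$. So it suffices to show that $P^j$ has norm at most $\frac12$ on mean-zero $L^2$ functions, where $j=\lceil\delta^{-c_0/2}\rceil$.

Suppose this fails along a sequence $\delta\to0$. Let $l=\lceil C\log(1/\delta)\rceil$ with $C$ large. We find $4l+2$ consecutive iterates $V_i$, with norms comparable to $1$, over which the squared norm drops by at most $\delta^{c_0/3}$.

The drop at one step is $\int\operatorname{Var}_{\mathcal K(x,\cdot)}(V_i)\,dm(x)$. By the lower bound on $\mathcal K$, the function $V_i$ is within $O(\delta^{c_0/6})$ in $L^2$ of $\mathcal KV_i$. It is equally close to its mollification at scale $c\eta$, which has Lipschitz constant $O(\eta^{-d-1})$.

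Let $V$ be the middle iterate. For $|k|\le2l$, the function $V\circ f^k$ is then within $\delta^{c_0/8}$ of a function with this Lipschitz constant. Composing such a function with $f^{l}$ or $f^{-l}$ gives oscillation at most $\delta$ on stable or unstable plaques, respectively.

Therefore, for a small fixed $\kappa$, the function $V$ has majorants bounded in $L^2$ for all windows of length at most $l$. Also $\|M_lV-V\|_2\to0$. By (6.4), for each fixed $n$,
$$\|V-M_nV\|_2\lesssim e^{-cn}+o(1).$$
Each $M_n$ is compact, so a subsequence of the functions $V$ converges in $L^2$. The limit is nonzero, has mean zero and is essentially bisaturated. This is a contradiction. ∎

## 7. Finding good orbits on every unstable leaf

Given $\chi_1\ge\dots\ge\chi_d$ and constants $\varepsilon,C_0$, call $x$ *$n$-good* for $g$ if the derivative along its orbit satisfies
$$\operatorname{dev}(I)\le\varepsilon|I|+C_0\quad\text{for all intervals }I\subset[0,n].$$

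**Proposition 7.1.** *For each rough map $f_0$ there are $\chi_1\ge\dots\ge\chi_d$ with the following property. For every $\varepsilon>0$, there is a rough $f$ arbitrarily $C^\infty$-close to $f_0$, together with a large $N$, a small $t$, a constant $C_0$ and an open set $\mathcal O$, such that every $C^2$ map $g$ that is $C^2$-close to $f$ satisfies:*

1. *Every unstable ball of radius $t$ meets $\mathcal O$.*
2. *Let $y_0,\dots,y_{J-1}\in\mathcal O$, with $y_{j+1}$ in the unstable ball of radius $t$ about $g^Ny_j$. Then $g^{-(J-1)N}y_{J-1}$ is $JN$-good.*

*Proof.* *A law of large numbers.* Fix $r$ and put $j=\lceil\delta^{-1/20}\rceil$. Define $\chi(\delta)$ by
$$\chi_1+\dots+\chi_k=j^{-1}\,\mathbb E\log\|{\wedge^k}D_j\|,$$
for a noisy orbit of $f_0$ with initial law $m$. By Proposition 6.1, any other initial law changes the expectation by $o(j)$.

Cut a noisy orbit of length $q\ge\delta^{-1/9}$ into blocks of length $j$. By Azuma's inequality, the sum of the logarithmic norms of the blocks is $q(\chi_1+\dots+\chi_k)+o(q)$ with probability tending to one. This sum bounds $\log\|\wedge^kD_q\|$ from above. By Lemma 5.2, the logarithmic growth of any given $k$-vector falls short of it by $o(q)$ in expectation. These estimates are uniform in the starting point and in the $k$-vector.

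*Sampling.* Let $\varepsilon_1>0$, let $n=H'p$, and let $N=Hn$ be comparable to $\delta^{-1/8}$. Here the integer $H$ satisfies $2\lambda(H-1)>C_1$, and $H'$ is large in terms of $\varepsilon_1$. Put $t=e^{-2C_1p}$ and $C_2=\lceil2C_1/\lambda\rceil+1$. Consider two conditions on a point $y$ and a map $g$.

- (a) $\operatorname{dev}<\varepsilon_1p$ on each interval $[ip,(i+1)p]$ or $[ip,(i+2)p]$ contained in $[C_2p,N]$.
- (b) For all $k$,
$$\log\|{\wedge^k}Dg^{2n}(g^{-n}y)\|>\log\|{\wedge^k}Dg^n(g^{-n}y)\|+n(\chi_1+\dots+\chi_k)-\varepsilon_1n.$$

Given any segment up to time $\lceil 2C_1p/\lambda\rceil$, its noisy continuation satisfies both conditions, with room to spare, with probability tending to one. For (b), follow the most expanded $k$-vector of the past segment. The first $C_2p$ steps cost $O(p)$, which is less than $\varepsilon_1n/2$.

Take $r$ large in terms of $\varepsilon_1$, and then $\delta$ small. Lemma 5.3, with horizon $N$, gives a map $f=h\circ f_0$ for which every unstable ball of radius $t/2$ contains a point satisfying (a) and (b).

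Now let $\varepsilon_1\to0$ and $r\to\infty$, with $\delta$ so small that $f\to f_0$ in $C^\infty$. Pass to a subsequence along which $\chi(\delta)$ converges, and use the limit $\chi$ from now on. This replaces $\varepsilon_1$ by another quantity tending to zero. The maps $f$ are eventually rough.

By compactness, we can choose an open set $\mathcal O$ such that, for all $g$ close to $f$, (1) holds and (a), (b) hold throughout $\mathcal O$.

*Concatenation.* Let $y=g^{-(J-1)N}y_{J-1}$. At times $k\le(j+1)N$, the orbit of $y$ is within $O(te^{-2\lambda((j+1)N-k)})$ of the corresponding point on the orbit of $y_j$. By (3.2) and the choice of $t$ and $H$, conditions (a) and (b) hold at each $g^{jN}y$, up to an additive error $1$.

By (a) and Lemma 3.2, $\operatorname{dev}=O(\varepsilon_1n)$ on blocks of length $n$, and on pairs of such blocks, inside each $[jN,(j+1)N]$. Condition (b) gives the same bound for the pairs that straddle a time $jN$. A second application of Lemma 3.2 proves (2), once $\varepsilon_1$ is small. ∎

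## 8. Holonomy maps associated to loops

Take $f_0$ and $\chi$ as in Proposition 7.1, and assume $\theta\le\alpha$. Put
$$\chi^u=\chi_{d_u},\qquad\chi^s=-\chi_{d-d_s+1},\qquad\chi^*=\chi^u-\chi^s.$$
By (3.1), the numbers $\chi^u,\chi^s$ are positive, and the center exponents lie strictly between $-\chi^s$ and $\chi^u$. Choose $\gamma>0$ so that $4\gamma$ is smaller than $\chi^u$, $\chi^s$ and every nonzero difference between two of the numbers $\chi_1,\dots,\chi_d,\chi^*$.

Let $\varepsilon$ be small in terms of $\gamma,\lambda,\Lambda,\theta,d$. Let $f$ be given by Proposition 7.1 for a small fixed multiple of $\varepsilon$. Let $g$ range over a small $C^{2+\alpha}$-neighbourhood of $f$.

**Notation.** The integer $n$ is large. The symbol $\Gamma$ denotes quantities $e^{C\varepsilon n}$, and $\mathfrak e$ denotes quantities $e^{-cn}$, where $C,c>0$ are independent of $\varepsilon$. Put
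$$\ell^u_k=e^{-(\chi^u-2\varepsilon)(n-k)},\qquad\ell^s_k=e^{-(\chi^s-2\varepsilon)k},\qquad a_k=\ell^u_k\ell^s_k.$$
Writing $W_k=Dg^kW$, define a Finsler norm on $M$ by
$$\|W\|_n=\inf_{W=W'+W''}\Big(\max_{0\le k\le n}\frac{|W'_k|}{\ell^u_k}+\max_{0\le k\le n}\frac{|W''_k|}{\ell^s_k}\Big).$$
Let $B_n(x,\rho)$ denote its balls.

**Proposition 8.1.** *There is a radius $\rho_n=1/\Gamma$ with the following property. Let $\varphi$ be the indicator of an essentially bisaturated set of $g$, and let $x$ be $n$-good. Then there is $v_n(x)\in[0,1]$ such that every $h$ supported in $B=B_n(x,\rho_n)$ satisfies*
$$\Big|\int(\varphi-v_n(x))h\,dm\Big|\le\mathfrak e\,(\sup|h|+\operatorname{Lip}h)\,m(B),$$
*where the Lipschitz constant refers to $\|\cdot\|_n$. Moreover, every ball of radius $\rho_n^2$ centered in $B_n(x,\rho_n/2)$ has volume at least $m(B)/\Gamma$.*

### 8.1. Coordinates

Along the orbit of $x$, all subproducts of the derivative have the singular value gaps prescribed by $\chi$. These gaps give an invariant splitting with bounded angles, with one summand for each distinct exponent $\chi_i$. This follows from [BG], or from the invariant cones of the avalanche principle, applied separately to $E^s,E^c,E^u$. On the summand for $\chi_i$, growth over $k$ steps is $e^{(\chi_i\pm\varepsilon)k}$, up to a constant factor.

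Use exponential charts in which $g^kx=0$ and this splitting is a fixed coordinate splitting. Then $g$ becomes a sequence of maps $g_k$, bounded in $C^{2+\alpha}$. Superscripts denote coordinate components.

Write $E^c=E^-\oplus E^+$, with exponents below $\chi^*$ in $E^-$ and exponents above $\chi^*$ in $E^+$. An exponent equal to $\chi^*$ may go on either side.

Consider orbits staying within a small constant distance of $0$. Lemma 3.1 applies to the linearized equation along such an orbit, and to the linear equation satisfied by the difference of two of them. We use three boundary problems.

| Problem | Given at time $0$ | Given at time $n$ | Weights |
|---|---|---|---|
| (U) | $s,-,+$ | $u$ | $\ell^u_k$ or $e^{-\gamma k}\ell^u_k$ |
| (S) | $s$ | $-,+,u$ | $\ell^s_k$ or $e^{-\gamma(n-k)}\ell^s_k$ |
| (C) | $s,-$ | $+,u$ | $e^{\pm2\varepsilon(n-k)}a_k$, with a suitable sign |

The corresponding nonlinear problems are solved by the contraction principle.

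Put $R=e^{\sqrt\varepsilon n}$, and let $r_0$ be a small constant. Take $\sigma\in E^s$ and $\tau\in E^u$ of norm less than $r_0$, and $w=(z,\zeta)\in E^+\oplus E^-$ of norm less than $R$. Define two orbits as follows.

- $y^\flat$ solves (U) with data $\ell^u_0z$ at time $0$ and $\tau$ at time $n$.
- $y=y^\flat+\Delta$, where $\Delta$ solves (S) with data $\sigma$ at time $0$ and $\ell^s_n\zeta$ at time $n$.

Set $\Theta(\sigma,\tau,w)=y_0$. We have $y^s_0=\sigma$, $y^u_n=\tau$ and
$$|y^\flat_k|\lesssim(|\tau|+|z|e^{-\gamma k})\ell^u_k,\qquad|\Delta_k|\lesssim(|\sigma|+|\zeta|e^{-\gamma(n-k)})\ell^s_k.\tag{8.1}$$
Changing $w$ moves both orbits by at most $\mathfrak e$. They are Lipschitz in $(\sigma,\tau)$, uniformly in time.

By (C), the orbit $y^\flat$ is determined by the $(+,u)$-component of $y_n$. So $\Theta$ is injective.

Let $W$ be a tangent vector at $y_0$. Let $W^\flat$ solve (C) along $y^\flat$, with zero data at time $0$ and the data of $W$ at time $n$. Then
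$$d\sigma(W)=W^s_0,\quad d\tau(W)=W^u_n,\quad dz(W)=\frac{(W^\flat_0)^+}{\ell^u_0},\quad d\zeta(W)=\frac{(W-W^\flat)^-_n}{\ell^s_n}.\tag{8.2}$$
The difference $E=W-W^\flat$ satisfies
$$E_{k+1}=Dg_k(y^\flat_k)E_k+\mathsf B_k(\Delta_k,W_k),\tag{8.3}$$
where $\mathsf B_k$ is the mean of $D^2g_k$ on the segment $[y^\flat_k,y_k]$.

**Lemma 8.2.** *The norm $\|\cdot\|_n$ and the coordinate norm agree up to a factor $\Gamma(1+|w|)$. The logarithm of the density of $\Theta^*m$ changes by $O(n)$ times the uniform distance between the orbits $(y,y^\flat)$.*

*Proof.* If $|W_k|\le\ell^s_k$, then (C) gives $|W^\flat_k|\le\Gamma a_k$. If $|W_k|\le\ell^u_k$, then (8.3) and (C) give $|E_k|\le\Gamma(1+|w|)a_k$. In both cases (8.2) bounds the coordinates of $W$.

Conversely, unit variations of $(\sigma,\zeta)$ are $O(\ell^s_k)$, by (S). A unit variation of $(\tau,z)$ gives $W^\flat_k=O(\ell^u_k)$, by (U). The solution of (C) along $y$ with the same data differs from $W^\flat$ by at most $\Gamma(1+|w|)a_k$. It has the required values of $d\tau$ and $dz$. Correct it by a variation of $(\sigma,\zeta)$.

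Up to a constant, the density is a product of three Jacobians or their inverses. They are the Jacobians of $Dg^n$ on the coordinate plane $E^{cu}$ along $y$, and on the planes $E^+\oplus E^u$ and $E^u$ along $y^\flat$, each followed by the coordinate projection. Each is a product of $n$ one-step factors. By cone contraction, these factors are Lipschitz in the orbit. ∎

### 8.2. Stable and unstable moves

Let $U^v$ be the field tangent to the unstable bundle of $g$ with $d\tau(U^v)=v$. Let $S^v$ be the stable field with $d\sigma(S^v)=v$. Put $n_1=\lfloor n/2\rfloor$, and let $\Upsilon(\sigma)$ be $y^s_{n_1}/\ell^s_{n_1}$, evaluated at $\Theta(\sigma,0,0)$.

**Lemma 8.3.** *For $|v|\le1$, the quantities $d\sigma(U^v)$ and $d\tau(S^v)$ are $O(\mathfrak e)$, and*
$$dw(U^v)=\mathsf a(\sigma,\tau)v+\mathsf M(\tau)(v,\zeta)+O(\mathfrak e),\qquad dw(S^v)=\mathsf b(\tau)\,\partial_v\Upsilon(\sigma)+O(\mathfrak e).$$
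*Here $\mathsf a(\sigma,\tau)v$ is the value of $dw(U^v)$ at $w=0$, and $\mathsf M(\tau)$ is bilinear. The functions $\mathsf a,\mathsf b,\mathsf M,\partial\Upsilon$ have $\theta$-Hölder norms at most $\Gamma$, and the $\zeta$-component of $\mathsf M$ is $O(1)$.*

*Proof.* The first assertion follows from $|U^v_0|\lesssim\ell^u_0$ and $|S^v_n|\lesssim\ell^s_n$.

By Lemma 3.1, if the coefficients and normalized data of a boundary problem change by $\xi$, its solution changes by $O(\xi)$ times the weight. All our coefficients, including $\mathsf B_k$ and the invariant bundles, are $\theta$-Hölder in the orbits. So the normalized solutions are $\theta$-Hölder in $(\sigma,\tau)$, and depend on $w$ through the coefficients only by $O(\mathfrak e)$.

Take $W=U^v$. Split $\Delta=\Delta^\sigma+\Delta^\zeta$ linearly, according to its two boundary values. Then (8.2) and (8.3) give the first formula, with $\mathsf M$ coming from the source term
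$$\mathsf B_k(\Delta^\zeta_k,W_k)=O(|\zeta|e^{-\gamma(n-k)}a_k).$$
This is bounded by $|\zeta|$ times the weight of (C), which equals $\ell^s_n$ at time $n$. So the $\zeta$-component of $\mathsf M$ is $O(1)$.

It remains to see that $\mathsf M$ does not depend on $\sigma$. Changing $\sigma$ leaves $y^\flat$ fixed and moves $y_k$ by $O(\ell^s_k)$. It changes $\mathsf B_k$ and $W_k/\ell^u_k$ by $O((\ell^s_k)^\theta)$. By (S), it changes $\Delta^\zeta_k$ by $O(|\zeta|e^{-\gamma n}\ell^s_k)$. So the source term changes by at most $\mathfrak e\,a_k$.

Now take $W=S^v$. By (8.2), $dw(W)$ is a linear function of $W_n/\ell^s_n$, of norm at most $\Gamma$, determined by $y^\flat$. On $[n_1,n]$, the orbit $y$ is $\mathfrak e$-close to that of $\Theta(0,\tau,0)$. So, up to $O(\mathfrak e)$, $dw(W)$ is a linear function of $W^s_{n_1}/\ell^s_{n_1}$ that depends only on $\tau$.

On $[0,n_1]$, the orbit $y$ is $\mathfrak e$-close to that of $\Theta(\sigma,0,0)$. The vectors $W$ and $\partial_v\Theta(\sigma,0,0)$ solve (S) on this interval with the same initial data. Their final data are $O(\mathfrak e\,\ell^s_{n_1})$. Hence $W^s_{n_1}/\ell^s_{n_1}=\partial_v\Upsilon+O(\mathfrak e)$. ∎

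For $|\sigma|,|\tau|\le r_0/2$, let $H_{\sigma,\tau}$ be the *loop* that follows $U^\tau$, $S^\sigma$, $U^{-\tau}$, $S^{-\sigma}$, each for time one.

Let $\Psi(\tau)$ be the solution operator of the linear equation $\dot w=\mathsf M(v,\zeta)$ along the segment from $0$ to $\tau$. The equation is triangular with bounded diagonal part, so $\|\Psi^{\pm1}\|\le\Gamma$.

The linear parts of the two unstable legs cancel. So on the slice where the coordinates $\sigma,\tau$ vanish, $H_{\sigma,\tau}$ acts up to $O(\mathfrak e)$ as the translation of $w$ by
$$\mathfrak t(\sigma,\tau)=\int_0^1\Psi(s\tau)^{-1}\big(\mathsf a(0,s\tau)-\mathsf a(\sigma,s\tau)\big)\tau\,ds+\big(\Psi(\tau)^{-1}\mathsf b(\tau)-\mathsf b(0)\big)\Upsilon(\sigma).\tag{8.4}$$

### 8.3. The loops span the center

**Lemma 8.4.** *For every unit covector $\xi$ on $E^c$, there is $(\sigma,\tau)$ with $|\xi\cdot\mathfrak t(\sigma,\tau)|\ge1/\Gamma$.*

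*Proof.* Suppose first that the part of $\xi$ with exponents at least $\chi^*$ has norm at least $\frac12$. Let $t=e^{-C'\varepsilon n}$ with $C'$ large, and assume $|\xi\cdot\mathfrak t|\le t^{1+\theta}$ for all loops. Take $\tau=tv$, where $v$ is a unit vector with exponent $\chi^u$. Since $\mathsf a(0,0)=0$, formula (8.4) gives a linear form $\mathsf l$ with $|\mathsf l|\le\Gamma/t$ such that
$$F(\sigma):=\xi\cdot\mathsf a(\sigma,0)v+\mathsf l(\Upsilon(\sigma))=O(\Gamma t^\theta).\tag{8.5}$$
Here $\Gamma$ does not depend on $C'$. We shall show that $\sup|F|\ge1/\Gamma$, again with $\Gamma$ independent of $C'$. This is a contradiction when $C'$ is large.

*Step 1: transport to earlier times.* Let $y$ be the orbit of $\Theta(\sigma,0,0)$, let $W=U^v$ along it, and let $\bar W=U^v$ along the orbit of $0$. Let $\Xi_k$ be the covector $\xi\cdot dw$ transported along the orbit of $0$. Since $y^\flat=0$, we have $\xi\cdot\mathsf a(\sigma,0)v=\Xi_n(W_n)$.

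Write the unstable bundle as the graph of $e\colon E^u\to E^{cs}$. Solving backwards from time $n$ gives
$$|y_k-y^s_k|\lesssim(\ell^s_k)^2,\qquad|W^u_k-\bar W_k|\lesssim\ell^s_k|\bar W_k|,\qquad|e(y_k)|\lesssim(\ell^s_k)^\theta.$$

Put $T_k=\Xi_k\otimes\bar W_k$. Define linear forms on $E^s$ by $L_n=0$ and
$$L_k=L_{k+1}\circ Dg_k(0)+\Xi_{k+1}D^2g_k(0)(\,\cdot\,,\bar W_k),\tag{8.6}$$
adding $\mathsf l/\ell^s_{n_1}$ at $k=n_1$. Put $N_k=|T_k|+|L_k|$. Use the identity
$$\Xi_{k+1}(W_{k+1})-\Xi_k(W_k)=\Xi_{k+1}\big((Dg_k(y_k)-Dg_k(0))W_k\big)$$
and Taylor's formula. For $k\le n_1$, telescoping gives
$$F(\sigma)=\langle T_k,e(y_k)\rangle+L_k(y^s_k)+O\Big(\sum_{l\ge k}N_l(\ell^s_l)^{1+\theta}\Big).\tag{8.7}$$

*Step 2: growth of $N_k$.* Fix $\kappa>0$, small in terms of $\gamma,\lambda,\theta$ and independent of $\varepsilon$. Our assumption on $\xi$ gives $N_0\ge|T_0|\ge1/\Gamma$. We claim that
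$$N_k\lesssim N_0\,e^{(\chi^s+\kappa)k}.\tag{8.8}$$

The part of $T_k$ with exponents at least $\chi^*$ is $\lesssim|T_0|e^{(\chi^u-\chi^*+2\varepsilon)k}$, and $\chi^u-\chi^*=\chi^s$. The remaining part is at most $\Gamma e^{-\gamma(n-k)}e^{\chi^sk}$. So $T_k$ satisfies (8.8).

For $k\ge n_1$, (8.6) gives $|L_k|\le\Gamma t^{-1}e^{\chi^sk}$, which suffices. For $k\le n_1$, apply Lemma 3.1 to (8.6) with weight $e^{(\chi^s+\kappa)k}$. Prescribe at time $0$ the component dual to the exponent $-\chi^s$, and the other components at time $n_1$. This proves (8.8). So the error in (8.7) is $O(N_0e^{-ck})$.

*Step 3: a compactness argument.* We claim that $\sup|F|\gtrsim N_0$, if the neighbourhood of $f$ is small and $n$ is large.

Otherwise, take $g\to f$ and $n\to\infty$, normalize $N_0=1$, and pass to a limit. We obtain a forward orbit of $f$ with charts, and data $T_k,L_k$ satisfying (8.6) and (8.8). On a stable plaque of $f$ they satisfy
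$$\langle T_k,e(y_k)\rangle+L_k(y^s_k)=O(e^{-ck}).\tag{8.9}$$

In the $k$-th chart let $\alpha_0$ be the coordinate form $dy^u$, and put $\omega_k=T_k\cdot\alpha_0+L_k(y^s)\alpha_0$. Then $\omega_k(\mathbf e)$ is $\alpha_0(\mathbf e)$ times the left side of (8.9). Let $J_k$ be the unstable Jacobian of $f^k$ at the base point. On the plaque put $\hat\omega_k=(f^k)^*\omega_k/J_k$.

Consider the form $\omega_k-(J_k/J_{k+1})f^*\omega_{k+1}$ along the stable plaque at time $k$. It vanishes at $0$. By (8.6), its value on the coordinate plane $E^u$ vanishes to second order.

By domination and bounded distortion, $\wedge^{d_u}Df^k/J_k$ is bounded along the plaque. It maps the unit ball to within $O(e^{-\lambda k}+(\ell^s_k)^\theta)$ of the line representing that coordinate plane. Therefore
$$\sup|\hat\omega_{k+1}-\hat\omega_k|\lesssim N_k\,\ell^s_k\big(e^{-\lambda k}+(\ell^s_k)^\theta\big)\lesssim e^{-ck}.$$

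Since $f$ is smooth, every leafwise $C^j$ norm of $\hat\omega_k$ is $O(e^{\Lambda'k})$, with $\Lambda'$ independent of $j$. By interpolation, $\hat\omega_k$ converges in $C^\infty$. By (8.9), the limit vanishes on the unstable bundle.

All the $\hat\omega_k$ equal $T_0\cdot\alpha_0$ at $0$. Their values on the coordinate plane $E^u$ all have derivative $L_0$ there. So the limit is nonzero, and it is a relation for the rough map $f$. This contradiction proves the claim, and settles the first case.

*Step 4: the other covectors.* Otherwise, the part of $\xi$ with exponents below $\chi^*$ has norm at least $\frac12$. Repeat the construction for $g^{-1}$ with the same splitting, obtaining a chart $\Theta'$. The functions $\sigma,\tau$ are the same in both charts, and the loops of $\Theta'$ are the inverses of those of $\Theta$.

By (8.1), the sum of the orbits of $\Theta(0,0,(z,0))$ and $\Theta(0,0,(0,\zeta))$ is a pseudo-orbit with errors at most $\mathfrak e\,a_k$. By (C), it lies within $\mathfrak e\,a_k$ of a true orbit with the same boundary data. That orbit has coordinates $(0,0,w)+O(\mathfrak e)$ in both charts.

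With Lemma 8.2, this shows that the translation vectors for $\Theta'$ are $-\mathfrak t+O(\mathfrak e)$. The first case, applied to $g^{-1}$, completes the proof. ∎

### 8.4. Proof of Proposition 8.1

Fix an error $\mathfrak e_0$ that is valid in Section 8.2, and put $t_1=\mathfrak e_0^{1/2}$ and $t_2=t_1^{\theta/2}$. Consider a fixed Lipschitz bump function, rescaled to size $t_1$ in $\sigma,\tau$ and to size $t_2$ in $w$. Let $V(w)$ be the $m$-average of $\varphi$ against this bump centered at $(0,0,w)$.

The flows of $U^v$ and $S^v$ preserve $\varphi$ almost everywhere. They are translations in the plaque coordinates at time $n$ and time $0$, respectively. So their Jacobians are ratios of conditional densities, which are constant on the support of a bump up to a factor $1+O(t_1^\theta)$.

By Lemma 8.3, a loop carries the bump at $w$ to the bump at $w+\mathfrak t$, with relative error
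$$O\big(R\,\Gamma t_1^\theta/t_2+\mathfrak e_0/t_1\big)\le\mathfrak e.$$
By Lemma 8.2, the density of $m$ is constant on these bumps up to a factor $1+O(\mathfrak e)$. Hence
$$|V(w+\mathfrak t(\sigma,\tau))-V(w)|\le\mathfrak e\qquad\text{for }|w|\le R^{1/2}.$$

By Lemma 8.4, there are values $\mathfrak t_1,\dots,\mathfrak t_{d_c}$ of $\mathfrak t$ with determinant at least $1/\Gamma$. Join $0$ to $\mathfrak t_i$ by a path $\gamma_i\colon[0,1]\to\operatorname{Im}\mathfrak t$, and extend it by $\gamma_i(s+1)=\gamma_i(s)+\mathfrak t_i$.

The map $(s_i)\mapsto\sum\gamma_i(s_i)$ is within $\Gamma$ of a linear isomorphism, so it is onto by degree theory. Thus every $w$ of size at most $\Gamma$ is a sum of at most $\Gamma$ vectors $\pm\mathfrak t(\sigma,\tau)$. It follows that $|V(w)-V(0)|\le\mathfrak e$ for such $w$. Put $v_n(x)=V(0)$.

Now move these bumps by $S^\sigma$ and then by $U^\tau$. We obtain bumps centered at any $(\sigma,\tau,w)$ with $|\sigma|,|\tau|\le r_0/2$ and $|w|\le1$, sheared in $w$ by $\Psi(\tau)$. The average of $\varphi$ against each of them is $v_n(x)+O(\mathfrak e)$. A Lipschitz function $h$ is a superposition of these bumps, up to a uniform error $\Gamma t_2\operatorname{Lip}h$.

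Finally, choose $\rho_n=1/\Gamma$ so that $B_n(x,2\rho_n)$ has all coordinates smaller than $e^{-\varepsilon n}$. There the density of $m$ is constant up to a factor $2$. Both assertions now follow from Lemma 8.2. ∎

## 9. The proof of Theorem B

By Lemma A.1 and Proposition 5.4, rough maps are $C^r$-dense in $\mathcal{PH}^r$. So it suffices to show that, for the maps $g$ of Section 8, the indicator $\varphi$ of an essentially bisaturated set is almost everywhere constant. As $M$ is connected, we need only prove this near each point $p$.

*The numbers $v_n$ are stable.* The norms $\|\cdot\|_n$ and $\|\cdot\|_{n+1}$ are uniformly comparable, and $\|W\|_n\le e^{Cn}|W|$. Apply Proposition 8.1 twice to a common bump function. This gives
$$|v_n(x)-v_{n+1}(x)|\le\mathfrak e$$
for $(n+1)$-good $x$. It also gives $|v_n(x)-v_n(y)|\le\mathfrak e$ for $n$-good points at distance at most $e^{-C'n}$.

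Summing, we find $\delta_0>0$ with the following property. For each set $X$ of diameter at most $\delta_0$, there is a number $v$ such that
$$|v_n(y)-v|<\tfrac1{10}\quad\text{for all large }n\text{ and all }n\text{-good }y\in X.\tag{9.1}$$

*Moving mass onto good orbits.* By Proposition 7.1(1), there is a finite open cover $\{U_b\}$ of $M$ with maps $T_b\colon U_b\to\mathcal O$. Each $T_b$ is a translation along the plaques of an unstable box, and moves points by at most $t$. These maps are bi-Hölder, have Hölder Jacobians, and preserve $\varphi$ almost everywhere. Let $\psi_b$ be a Lipschitz partition of unity subordinate to the cover.

Start at a point $x_0$ near $p$. Put $y_j=T_{b_j}x_j$ and $x_{j+1}=g^Ny_j$. Fix the first $J_0$ letters $b_j$ so that these maps are defined on a neighbourhood $U$ of $p$. After that, choose $b_j$ with probability $\psi_{b_j}(x_j)$.

After $J$ steps, put $y=g^{-(J-1)N}y_{J-1}$ and $n=JN$. The point $y$ is $n$-good, and $\varphi(y)=\varphi(x_0)$ almost surely when $x_0$ has an absolutely continuous law. If $J_0$ is large and $U$ is small, all possible points $y$ lie in a set $X$ of diameter at most $\delta_0$.

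Let $x_0$ have a Lipschitz probability density $h_0$ supported in $U$. For a fixed word $\mathbf b$, the contribution to the density of $y$ is
$$P_{\mathbf b}(y)=h_0(x_0)\prod_{J_0\le j<J}\psi_{b_j}(x_j)\prod_{j<J}\operatorname{Jac}T_{b_j}(x_j)^{-1}.$$
Let $X_{\mathbf b}$ be the set of $y$ for which $h_0(x_0)$ and all the factors $\psi_{b_j}(x_j)$ are at least $J^{-2}$. The total mass outside these sets is $O(1/J)$.

*The density is nearly constant on balls.* Let $y\in X_{\mathbf b}$ and $y'\in B_n(y,\rho_n)$. Their orbits are $\rho_n$-close up to time $n$.

The points $x_j$ are recovered backwards by the maps $T_b^{-1}g^{-N}$. These maps are Hölder, and they contract unstable plaques because $N$ is large. Moreover, $x_j$ lies on the plaque through $g^{jN}y$, and the plaques through $g^{jN}y$ and $g^{jN}y'$ are $O(\rho_n^\theta)$-close.

Backward induction on $j$ therefore shows that the points $x'_j$ are defined and that $d(x_j,x_j')\lesssim\rho_n^c$. So
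$$P_{\mathbf b}(y')=P_{\mathbf b}(y)\big(1+O(J^3\rho_n^c)\big).$$

*Conclusion.* Take a maximal $\rho_n/10$-separated set $\{z_i\}$ in $X_{\mathbf b}$, for the metric $\|\cdot\|_n$. By the volume estimate of Proposition 8.1, the balls $B_n(z_i,\rho_n/5)$ have overlap at most $\Gamma$. So there are functions $h_i\geq 0$ supported in these balls, with $\operatorname{Lip}h_i\le\Gamma$, whose sum is at most $1$ and equals $1$ on $X_{\mathbf b}$.

Apply Proposition 8.1 and (9.1) to each $h_i$, multiply by $P_{\mathbf b}(z_i)$, and sum over $i$ and $\mathbf b$. The errors from Proposition 8.1 total at most $\mathfrak e\,\Gamma$. Letting $J\to\infty$ gives
$$\Big|\int\varphi h_0\,dm-v\Big|\le\frac1{10}.$$

This holds for every Lipschitz probability density $h_0$ supported in $U$. Since $\varphi$ takes only the values $0$ and $1$, it is almost everywhere constant on $U$. ∎

## Appendix A. Smoothing

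Zehnder [Ze] treated volume preserving smoothing in Hölder classes. The integer case needed here follows from a commutator estimate of the kind used in [CET].

**Lemma A.1.** *For integers $r\ge2$, smooth volume preserving diffeomorphisms are $C^r$-dense among the $C^r$ ones.*

*Proof.* Embed $M$ in a Euclidean space, with tubular projection $\pi$. Put $F=f\circ\pi$ and $Y=(x,F,DF)\in C^{r-1}$. Let the subscript $\epsilon$ denote convolution with an even mollifier. The maps $f^\epsilon=\pi\circ F_\epsilon|_M$ are smooth and converge to $f$ in $C^r$.

Let $\mathcal J(x,y,P)$ be the Jacobian of
$$D\pi(y)\circ P\circ\big(D\pi(x)|T_{\pi x}M\big)^{-1}.$$
Then $\mathcal J(Y)=1$ near $M$. So on $M$,
$$\operatorname{Jac}f^\epsilon-1=\mathcal J(Y_\epsilon)-\mathcal J(Y)_\epsilon.$$

The derivatives of this expression of order at most $r-1$ are sums of two kinds of terms. The first kind is $\Phi(Z_\epsilon)-\Phi(Z)_\epsilon$, with $\Phi$ smooth and $Z\in C^1$. The second is
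$$D\mathcal J(Y_\epsilon)\,b_\epsilon-(D\mathcal J(Y)\,b)_\epsilon,\qquad b\in C^0.$$
Both are $O(\epsilon)$ in $C^0$ and $O(1)$ in $C^1$. By interpolation, $\operatorname{Jac}f^\epsilon\to1$ in $C^{r-1,1/2}$.

The linearization of $u\mapsto\operatorname{Jac}(\exp\nabla u)$ at $0$ is the Laplacian associated with $m$. So the inverse function theorem solves
$$\operatorname{Jac}(\exp\nabla u)=\operatorname{Jac}f^\epsilon$$
with $u\to0$ in $C^{r+1,1/2}$. The solution is smooth by elliptic regularity. The maps $f^\epsilon\circ(\exp\nabla u)^{-1}$ are smooth, preserve $m$, and converge to $f$ in $C^r$. ∎
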